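\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\tilde{e}}
\newcommand{\f}{\tilde{f}}
\newcommand{\one}{\mathbf{1}}
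\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\dm}{\diamond}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{PBW bases and MV polytopes in all symmetrizable types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In finite and affine type, Mirkovi\'c--Vilonen (MV) polytopes can be built from PBW bases, from KLR algebras, from preprojective algebras, or combinatorially, and the results agree. We extend this to every symmetrizable Kac--Moody algebra, with the usual restriction to symmetric type for preprojective algebras. The combinatorial description consists of an explicit formula in rank 2 and an associativity rule that generates all higher ranks. As an application we determine the string data of the semistable elements, and obtain an exact count for the multiplicities of primitive imaginary roots, in every rank 2 hyperbolic type. The comparison rests on a uniqueness theorem for decorated polytopes that holds in all types.
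\end{abstract}

\maketitle

\section{Introduction}

Fix a symmetrizable Kac--Moody algebra $\g$, and let $B(-\infty)$ be the crystal of $U^+(\g)$. In finite type, the affine Grassmannian attaches to each $b\in B(-\infty)$ a polytope \cite{And,Kam10} whose edges display all the Lusztig data of $b$ at once. Four other descriptions of these MV polytopes have been carried over to affine type.
\begin{enumerate}
\item\label{i:hn} Baumann, Kamnitzer and Tingley \cite{BKT} use the dimension vectors of the submodules of a general module over a preprojective algebra. This requires a symmetric Cartan matrix.
\item\label{i:pbw} Muthiah and Tingley \cite{MT14,MT18} use affine PBW bases, building on \cite{BN}.
\item\label{i:klr} Tingley and Webster \cite{TW} use the restrictions of a simple module over a Khovanov--Lauda--Rouquier (KLR) algebra.
\item\label{i:comb} Baumann, Dunlap, Kamnitzer and Tingley \cite{BDKT} give combinatorial rules in rank 2. Higher ranks are governed by their 2-faces \cite{BKT,TW}.
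\end{enumerate}
The main theorem of \cite{MT14} identifies \eqref{i:hn}, \eqref{i:pbw} and \eqref{i:comb} in the rank 2 affine cases where they are defined. The other affine types are treated in \cite{TW,MT18}. In finite type, Baumann \cite{Bau} has since explained such coincidences by his notion of a polite basis.

Much less is known in indefinite type. Constructions \eqref{i:hn} and \eqref{i:klr} still produce polytopes, but we know of no comparison between them, and of no version of \eqref{i:pbw} or \eqref{i:comb}. Tingley and Webster ask for an intrinsic characterization of their polytopes in general type, and say that they have no conjecture for a combinatorial one \cite[Introduction]{TW}. Even for rank 2 hyperbolic algebras, Tingley \cite{Tin} obtains only necessary conditions on the string data of a semistable element; see \cite{CT} for related work in rank 3. The difficulty is that the usual argument with Saito reflections finds the vertex maximizing a linear form only when the form lies in the Tits cone or its negative. In indefinite type such forms are not dense.

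We prove that \emph{all four descriptions exist and agree for every symmetrizable $\g$}, with \eqref{i:hn} restricted to symmetric type (Theorems \ref{th:unique}, \ref{th:pbw}, \ref{th:klr} and \ref{th:hn}). The agreement includes decorations. We label each vertex by a pair of elements of $B(-\infty)$, which in \eqref{i:hn} record a submodule and its quotient. For \eqref{i:pbw} we construct PBW-type bases of the crystal lattice in all types.

The combinatorial description has two parts. In rank 2, the directions missed by Saito reflections obey a two-term recursion (Theorem \ref{th:rank2}), which gives a closed formula in terms of string data (Corollary \ref{cor:formula}). For a weight involving three or more simple roots, the MV polytopes are the connected components of an explicit graph built from smaller MV polytopes (Theorem \ref{th:graph}). Together these give a recursive answer to the question of Tingley and Webster. The rank 2 formula also replaces the upper bounds on root multiplicities in \cite{Tin} by an exact count, with no symmetry assumption (Theorem \ref{th:mult}). Unlike the Dyck path formula of \cite{KLL}, this count has no signs.

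As in \cite{MT14}, the comparison goes through a uniqueness theorem. Several other ideas are borrowed. The bialgebra framework of \S\ref{ss:polite} is adapted from \cite{Bau}, and the splitting of modules used in \S\ref{sec:compare} is due to \cite{BKT,TW}. The rank 2 recursion has the shape of the Anderson--Mirkovi\'c conjecture, which concerns chamber weights in finite type \cite{Kam07}. Bozec's semistability criterion for components of the global nilpotent cone \cite{Boz} suggested that such a formula should exist. We do not treat MV cycles.

Section \ref{sec:background} fixes notation. In \S\ref{sec:mv} we state the characterization, derive the combinatorial description from it, and deduce uniqueness. In \S\ref{sec:pbw} we prove existence using the canonical basis. In \S\ref{sec:compare} we treat KLR algebras, preprojective algebras and root multiplicities.

\section{Background}\label{sec:background}

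\subsection{Quantum groups and the canonical basis}
We use the following notation.
\begin{itemize}
\item $\alpha_i$, $\alpha_i^\vee$ and $s_i$, for $i\in I$, are the simple roots, coroots and reflections. $W$ is the Weyl group.
\item $Q\supset Q_+$ are the root lattice and its positive part, and $\mu\le\nu$ means $\nu-\mu\in Q_+$. The invariant form on $Q\otimes\mathbb R$ is $(\cdot,\cdot)$.
\item $\n$ is the positive part of $\g$, with Chevalley generators $E_i$.
\item $\U^+=\bigoplus_\nu\U_\nu$ is the positive part of the quantum group over $\mathbb Q(q)$, and $\cB$ is its canonical basis.
\item $\cA\subset\mathbb Q(q)$ is the ring of functions regular at $q=\infty$, and $\cL$ is the $\cA$-span of $\cB$.
\end{itemize}
We need the following facts from \cite[\S1.2 and Chapter 14]{Lus93}. There is an algebra map $r\colon\U^+\to\U^+\otimes\U^+$, where the target has the product
$(X_1\otimes X_2)(Y_1\otimes Y_2)=q^{(\wt X_2,\wt Y_1)}X_1Y_1\otimes X_2Y_2$.
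There is a nondegenerate symmetric form on $\U^+$ with $(XY,Z)=(X\otimes Y,r(Z))$. The elements of $\cB$ are bar invariant, have structure constants in $\mathbb Z[q,q^{-1}]$, and are almost orthonormal: $(b,c)\in\delta_{b,c}+q^{-1}\cA$. At $q=1$ they give a basis of $U(\n)$.

\subsection{Crystals}\label{ss:crystals}
Write $B=B(-\infty)$, with lowest element $\one$, raising operators $\e_i$ and lowering operators $\f_i$. Put
\[
\ph_i(b)=\max\{n:\f_i^nb\ne\emptyset\},\qquad
\eps_i(b)=\ph_i(b)-\langle\alpha_i^\vee,\wt b\rangle,\qquad
\f_i^{\max}b=\f_i^{\ph_i(b)}b.
\]
A star denotes conjugation by Kashiwara's involution $*$. We identify $B$ with $\cB$ so that the unstarred operators go with multiplication on the right.

The two crystal structures interact as follows; see \cite[\S3.2]{KS} and \cite[\S1.1]{TW}. For $i\ne j$, the operators $\e_i$ and $\e_j^*$ commute, $\e_j^*$ preserves $\ph_i$, and $\e_i$ preserves $\ph_j^*$. For fixed $i$, the component of $b$ under $\e_i,\f_i,\e_i^*,\f_i^*$ contains a unique $c$ with $\ph_i(c)=\ph_i^*(c)=0$. Its \emph{width} is $w=w_i(b)=-\langle\alpha_i^\vee,\wt c\rangle\ge0$. Put $c(s,t)=\e_i^s(\e_i^*)^tc$. The component consists of the elements
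\begin{equation}\label{eq:triangle}
b=\e_i^v\,c(s,t),\qquad s,t,v\ge0,\quad s+t\le w,\quad v=0\text{ unless }s+t=w,
\end{equation}
and these satisfy $\f_i^{\max}b=c(0,t)$ and $(\f_i^*)^{\max}b=c(s,0)$.

The \emph{Saito reflection} \cite{Sai} is $\sigma_i\,c(s,0)=c(0,w-s)$. It is a bijection from $\{\ph_i^*=0\}$ to $\{\ph_i=0\}$ with inverse $*\sigma_i*$, and it acts on weights by $s_i$. If $\ph_i^*(b)=0$, then
\begin{equation}\label{eq:saito}
(\f_i^*)^{\max}\sigma_ib=\f_i^{\max}b,\qquad \ph_i^*(\sigma_ib)=\eps_i(b)\ge0 .
\end{equation}

\section{MV polytopes in symmetrizable type}\label{sec:mv}

\subsection{Decorated polytopes}

\begin{Definition}
A {\bf decorated polytope} of weight $\nu\in Q_+$ is the convex hull of a subset of $\{\mu\in Q:0\le\mu\le\nu\}$ containing $0$ and $\nu$, together with a {\bf label} $(x,y)\in B\times B$ at each vertex $\mu$, such that $\wt x=\mu$ and $\wt y=\nu-\mu$.
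\end{Definition}

A linear form $\theta$ on $Q\otimes\mathbb R$ is {\bf generic} if it is injective on $Q$. Such a form attains its maximum on a decorated polytope at a single vertex, the {\bf $\theta$-vertex}. We write $\theta\le\eta$ if $\theta(\alpha_i)\le\eta(\alpha_i)$ for all $i$, and we abbreviate $\theta(\wt b)$ to $\theta(b)$.

Suppose a decorated polytope $P_b$ of weight $\wt b$ is given for each $b\in B$. Set
\[
h_b(\theta)=\max_{P_b}\theta\ \ge0,\qquad g_b(\theta)=\theta(b)-h_b(\theta)\ \le0 .
\]
For generic $\theta$, let $(b_\theta,b^\theta)$ be the label of the $\theta$-vertex, so that $h_b(\theta)=\theta(b_\theta)$ and $g_b(\theta)=\theta(b^\theta)$. Put
\[
\cT_\theta=\{b:g_b(\theta)=0\},\qquad\cF_\theta=\{b:h_b(\theta)=0\}.
\]
If $\theta\le\eta$ then $\cT_\theta\subset\cT_\eta$ and $\cF_\eta\subset\cF_\theta$.

\subsection{Definition and characterization of MV polytopes}

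\begin{Theorem}\label{th:unique}
For every symmetrizable $\g$ there is a unique map $b\mapsto P_b$ from $B(-\infty)$ to decorated polytopes with the following properties, for all $b$, all $i$ and all generic $\theta,\eta$.
\begin{enumerate}
\item[(W)] $P_b$ has weight $\wt b$. Its vertices $0$ and $\wt b$ are labeled $(\one,b)$ and $(b,\one)$.
\item[(F)] The map $b\mapsto(b_\theta,b^\theta)$ is a bijection $B\to\cT_\theta\times\cF_\theta$. We denote its inverse by $(x,y)\mapsto x\dm_\theta y$.
\item[(H)] If $\theta\le\eta$, then $(b_\eta)_\theta=b_\theta$, $(b^\theta)^\eta=b^\eta$ and $(b_\eta)^\theta=(b^\theta)_\eta$.
\item[(C1)] $P_b\subset P_{\e_ib}$. Equivalently, $h_b\le h_{\e_ib}$.
\item[(C2)] Let $d=\f_i^{\max}b$. If $h_d(\theta)=h_b(\theta)$, then $d=b_\theta\dm_\theta\f_i^{\max}(b^\theta)$. The hypothesis always holds when $\theta(\alpha_i)<0$.
\item[(C3)] $\alpha_i+P_b\subset P_{\e_i^*b}$. Equivalently, $g_{\e_i^*b}\le g_b$.
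\item[(C4)] Let $d=(\f_i^*)^{\max}b$. If $g_d(\theta)=g_b(\theta)$, then $d=(\f_i^*)^{\max}(b_\theta)\dm_\theta b^\theta$. The hypothesis always holds when $\theta(\alpha_i)>0$.
\item[(S)] If $\theta(\alpha_i)>0$ and $\ph_i^*(b)=0$, then the $s_i\theta$-vertex of $P_{\sigma_ib}$ is labeled $(\sigma_i(b_\theta),\sigma_i(b^\theta))$.
\end{enumerate}
We call $P_b$ the {\bf MV polytope} of $b$, and denote it by $MV_b$.
\end{Theorem}

Comparing weights in (C2) and (C4) gives
\begin{equation}\label{eq:phi}
\ph_i(b)=\ph_i(b^\theta)\ \text{ if }\theta(\alpha_i)<0,\qquad
\ph_i^*(b)=\ph_i^*(b_\theta)\ \text{ if }\theta(\alpha_i)>0 .
\end{equation}
Applied to $b$ and to $b^\theta$, this shows that the reflections in (S) are defined.

\begin{Remark}
Conditions (C2), (C4) and (S) extend the crystal and reflection conditions of \cite{MT14}. The condition (I) of that paper, which names imaginary edges by partitions, is particular to affine type. It is neither used nor reproved here. Our edges are named by elements of $B$, namely the elements $(b_\eta)^\theta$ in (H).
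\end{Remark}

\begin{Remark}\label{rem:star}
If $b\mapsto P_b$ satisfies the conditions, then so does $b\mapsto\wt b-P_{b^*}$, with each label $(x,y)$ replaced by $(y^*,x^*)$. This exchanges $h_b(\theta)$ with $-g_{b^*}(-\theta)$. So every consequence of the conditions has a starred version.
\end{Remark}

Existence is proved in \S\ref{sec:pbw}. For the rest of this section we assume that $b\mapsto P_b$ satisfies the conditions, and we compute it.

\begin{Lemma}\label{lem:basic}
Let $\theta$ be generic with $\theta(\alpha_i)>0$, let $b=x\dm_\theta y$, and let a prime denote $\f_i^{\max}$. Then
\begin{align}
g_b(\theta)&\le g_{b'}(\theta)+\ph_i(b)\theta(\alpha_i),\quad\text{that is, }h_b(\theta)\ge h_{b'}(\theta),\tag{A}\\
g_b(\theta)&\le g_{b'}(s_i\theta).\tag{B}
\end{align}
If {\rm(A)} is an equality, then $b'=x\dm_\theta y'$ and $\ph_i(b)=\ph_i(y)$. If {\rm(B)} is an equality and $\ph_i^*(b)=0$, then $b'=x'\dm_{s_i\theta}\sigma_iy$ and $\ph_i(b)=\ph_i(x)+\langle\alpha_i^\vee,\wt y\rangle$.
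\end{Lemma}

\begin{proof}
The statements about (A) follow from (C1) and (C2). With $b$ as in \eqref{eq:triangle}, conditions (C4), (S) and (C3) give in turn
\[
g_b(\theta)=g_{c(s,0)}(\theta)=g_{c(0,w-s)}(s_i\theta)\le g_{c(0,t)}(s_i\theta).
\]
This is (B), and it is an equality when $s+t=w$. If (B) is an equality and $\ph_i^*(b)=0$, then by \eqref{eq:saito} we may apply (C4) to $\sigma_ib=\sigma_ix\dm_{s_i\theta}\sigma_iy$. This gives $b'=x'\dm_{s_i\theta}\sigma_iy$. Comparing weights gives $\ph_i(b)$.
\end{proof}

\subsection{Rank 2}
In this subsection $I=\{i,j\}$. Let $\Theta$ be the set of generic $\theta$ whose kernel is spanned by a vector $\gamma$ with $(\gamma,\gamma)\le0$. It is stable under $W$, and is empty unless $\g$ is hyperbolic. Each $\theta\in\Theta$ has opposite signs on $\alpha_i$ and $\alpha_j$.

\begin{Lemma}\label{lem:shift}
If $\theta\in\Theta$ and $\theta(\alpha_i)>0$, then $\theta\le t\cdot s_js_i\theta$ for some $t>0$.
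\end{Lemma}

\begin{proof}
Put $p=-\langle\alpha_i^\vee,\alpha_j\rangle$, $p'=-\langle\alpha_j^\vee,\alpha_i\rangle$, $u=\theta(\alpha_i)$, $v=-\theta(\alpha_j)$ and $z=(s_i\theta)(\alpha_j)=pu-v$. All of these are positive. The form $s_js_i\theta$ takes the values $p'z-u$ and $-z$ on $\alpha_i$ and $\alpha_j$. With $t=v/z$ we need $uz\le v(p'z-u)$, that is, $pu^2-pp'uv+p'v^2\le0$. This is the condition $(\gamma,\gamma)\le0$ for $\gamma=v\alpha_i+u\alpha_j$.
\end{proof}

\begin{Theorem}\label{th:rank2}
Let $\theta\in\Theta$ with $\theta(\alpha_i)>0$. For all $b\in B$, with $b'=\f_i^{\max}b$,
\begin{equation}\label{eq:rec}
g_b(\theta)=\min\{\,g_{b'}(\theta)+\ph_i(b)\theta(\alpha_i),\ g_{b'}(s_i\theta)\,\}.
\end{equation}
\end{Theorem}

\begin{proof}
Put $\eta=s_i\theta$, so that $\eta(\alpha_i)<0<\eta(\alpha_j)$. A prime always denotes $\f_i^{\max}$. Along with \eqref{eq:rec} we prove that, if $b=x\dm_\theta y$ and $\ph_i^*(b)=0$, then
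\begin{equation}\label{eq:X}
g_b(\eta)\ge M(x,y):=\min\{\,g_y(\eta),\ \eta(y)-\ph_i(x)\theta(\alpha_i)\,\}.
\end{equation}
The starred version says that, if $b=x\dm_\eta y$ and $\ph_i(b)=0$, then
\begin{equation}\label{eq:Xstar}
h_b(\theta)\le\max\{\,h_x(\theta),\ \theta(x)+\ph_i^*(y)\theta(\alpha_i)\,\}.
\end{equation}
We use induction on the height of $\wt b$, for both choices of $i$, all $\theta$, and all maps satisfying the conditions at once. Thus the starred statements are available by Remark \ref{rem:star}. The case $b=\one$ is trivial.

Call $b$ \emph{good} if \eqref{eq:rec} holds, that is, if (A) or (B) is an equality. We will use the following observation twice.
\begin{itemize}
\item[($\dagger$)] Suppose $d$ is good, $g_d(\theta)=g_b(\theta)$, $\ph_i(d)=\ph_i(b)$, and $b'$ is obtained from $d'$ by starred raising operators. Then $b$ is good.
\end{itemize}
Indeed $g_{b'}\le g_{d'}$ by (C3), so the right side of \eqref{eq:rec} is at most $g_d(\theta)=g_b(\theta)$.

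\smallskip
\emph{Step 1: $b$ is good if $\ph_i^*(b)>0$.}
Write $b$ as in \eqref{eq:triangle}. If $s+t=w$, we saw that (B) is an equality. Otherwise $b=c(s,t)$ with $t>0$, and ($\dagger$) applies to $d=c(s,0)$ by (C4) and induction.

\smallskip
\emph{Step 2: $b$ is good if $\ph_j(b)>0$.}
By Step 1 we may assume $\ph_i^*(b)=0$, so $\ph_j^*(b)>0$. Put $d=(\f_j^*)^{\max}b$. Then $\ph_i(d)=\ph_i(b)$ and $d'=(\f_j^*)^{\max}b'$. The starred version of Step 1, for the index $j$, shows that $g_b(\theta)=g_d(\theta)$ or $h_b(\theta)=h_d(s_j\theta)$. In the first case apply ($\dagger$). In the second, since $(s_j\theta)(\alpha_i)<0$, condition (C2) and the starred version of (B) give
\[
h_b(\theta)=h_{d'}(s_j\theta)\le h_{b'}(\theta),
\]
so (A) is an equality.

\smallskip
\emph{Step 3: every $b$ is good.}
Suppose not. Among the elements of the given weight that are not good, choose $b=x\dm_\theta y$ with $h_b(\theta)$ as large as possible. By Steps 1 and 2 and \eqref{eq:phi}, $\ph_i^*(x)=\ph_i^*(y)=\ph_j(y)=0$. If $y=\one$, then $g_b(\theta)=0$ and (B) is an equality. So $y\ne\one$, and hence $\ph_i(y)>0$. We construct $a\in B$ and $n>0$ such that
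\begin{equation}\label{eq:a}
\wt a=\wt b-n\alpha_i,\qquad\ph_i(a)=0,\qquad h_a(\theta)\le\theta(x),\qquad g_a(\eta)\ge\theta(y),
\end{equation}
with equality in at least one of the two inequalities.

\emph{Case 1: $\ph_i(x)\le\eps_i(y)$.} We have $y'\in\cF_\theta$ by (C1). Put $a=x\dm_\theta y'$ and $n=\ph_i(y)$. Then $h_a(\theta)=\theta(x)$ and $\ph_i^*(a)=0$. By induction $a$ is good, so by Lemma \ref{lem:basic} the number $\ph_i(a)$ is either $\ph_i(y')=0$ or
\[
\ph_i(x)+\langle\alpha_i^\vee,\wt y'\rangle=\ph_i(x)-\eps_i(y)-n<0 .
\]
Hence $\ph_i(a)=0$. Next, $g_{y'}(\eta)\ge g_y(\theta)=\theta(y)$ by (B), and
\[
\eta(y')-\ph_i(x)\theta(\alpha_i)=\theta(y)+(\eps_i(y)-\ph_i(x))\theta(\alpha_i)\ge\theta(y).
\]
So \eqref{eq:X} for $a$ gives $g_a(\eta)\ge\theta(y)$.

\emph{Case 2: $\ph_i(x)>\eps_i(y)$.} We have $x'\in\cT_\eta$ by (B), and $\sigma_iy\in\cF_\eta$ by (S). Put
\[
a=x'\dm_\eta\sigma_iy,\qquad n=\ph_i(x)+\langle\alpha_i^\vee,\wt y\rangle>\ph_i(y).
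\]
Then $g_a(\eta)=\theta(y)$, and $\ph_i(a)=0$ by \eqref{eq:phi}. By \eqref{eq:Xstar} for $a$, \eqref{eq:saito} and (C1),
\[
h_a(\theta)\le\max\{h_{x'}(\theta),\ \theta(x')+\eps_i(y)\theta(\alpha_i)\}\le\theta(x).
\]
In this case we also need $\ph_i^*(\e_i^na)=0$. The starred versions of \eqref{eq:rec} and Lemma \ref{lem:basic}, applied to $a$ and $\eta$, show that $\ph_i^*(a)$ is either $\ph_i^*(x')=0$ or
\[
\ph_i^*(\sigma_iy)+\langle\alpha_i^\vee,\wt x'\rangle=\eps_i(y)-\ph_i(x)-\eps_i(x)<0 .
\]
So $\ph_i^*(a)=0$. The width of $a$ is $-\langle\alpha_i^\vee,\wt a\rangle=n+\eps_i(x)\ge n$, and $\ph_i^*(\e_i^na)=0$ follows from \eqref{eq:triangle}.

In both cases put $d=\e_i^na$, so that $d'=a$ and $\wt d=\wt b$. Inequality (A) in Case 1, or (B) in Case 2, gives $h_d(\theta)\ge\theta(x)=h_b(\theta)$. If this were strict, $d$ would be good by the choice of $b$. But then $h_d(\theta)=h_a(\theta)\le\theta(x)$ or $g_d(\theta)=g_a(\eta)\ge\theta(y)$, and either contradicts strictness. Hence $h_d(\theta)=\theta(x)$.

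It follows that (A) is an equality for $d$ in Case 1, and that (B) is an equality for $d$ in Case 2. By Lemma \ref{lem:basic}, the pair $(d_\theta,(d^\theta)')$ equals $(x,y')$ in Case 1, and $((d_\theta)',d^\theta)$ equals $(x',y)$ in Case 2. An element $z$ is determined by $z'$ and $\wt z$. So $d=x\dm_\theta y=b$, and $b$ is good after all.

\smallskip
\emph{Step 4: proof of \eqref{eq:X}.}
Suppose first that $m=\ph_j(b)>0$, and let a bar denote $\f_j^{\max}$. By (C2), $\bar b=x\dm_\theta\bar y$ and $m=\ph_j(y)$. Also $\ph_i^*(\bar b)=0$. Step 3, applied to $\eta$ and $j$, gives
\[
g_b(\eta)=\min\{g_{\bar b}(\eta)+m\eta(\alpha_j),\ g_{\bar b}(s_j\eta)\}.
\]
By induction the first term is at least $M(x,\bar y)+m\eta(\alpha_j)$, which is at least $M(x,y)$ by (A) for $y$. By Lemma \ref{lem:shift} and (H), the second term equals $g_{\bar y}(s_j\eta)$, which is at least $g_y(\eta)$ by (B).

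Now suppose $\ph_j(b)=0$, so that $n=\ph_i(b)>0$. By (C2), $g_b(\eta)=g_{b'}(\eta)-n\theta(\alpha_i)$. If (A) is an equality for $b$, then $b'=x\dm_\theta y'$ and $n=\ph_i(y)$. Induction and (C2) for $y$ then give
\[
g_b(\eta)\ge M(x,y')-n\theta(\alpha_i)=M(x,y).
\]
Otherwise (B) is an equality, so $n=\ph_i(x)+\langle\alpha_i^\vee,\wt y\rangle$ and
\[
g_b(\eta)=\theta(y)-n\theta(\alpha_i)=\eta(y)-\ph_i(x)\theta(\alpha_i).\qedhere
\]
\end{proof}

To solve the recursion, take $I=\{0,1\}$ and read subscripts of $\alpha$, $s$, $\ph$ and $\f$ modulo 2. Put $b[0]=b$ and $b[k+1]=\f_k^{\max}b[k]$. The numbers $a_k=\ph_k(b[k])$ are the {\bf string data} of $b$. Let $\beta_{-1}=-\alpha_1$, and $\beta_r=s_0s_1\cdots s_{r-1}\alpha_r$ for $r\ge0$.

\begin{Corollary}\label{cor:formula}
Let $\g$ be hyperbolic of rank 2. Let $\theta$ be any form with $\theta(\alpha_0)>0$ that vanishes on some $\gamma\neq0$ with $(\gamma,\gamma)\le0$. Then
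\[
g_b(\theta)=\min\ \sum_{k=0}^{m-1}\theta\bigl(a_{2k+r_k}\,\beta_{r_k}-a_{2k+r_k+1}\,\beta_{r_k-1}\bigr),
\]
where the minimum is over all $m\ge0$ and all integers $0\le r_0\le\dots\le r_{m-1}$.
\end{Corollary}

\begin{proof}
Only finitely many linear functions of $\theta$ occur on the right, so by continuity we may take $\theta\in\Theta$. Put $G(k,r)=g_{b[2k+r]}(\theta\circ s_0\cdots s_{r-1})$. Theorem \ref{th:rank2} and (C2) give
\[
G(k,r)=\min\bigl\{G(k+1,r)+\theta(a_{2k+r}\beta_r-a_{2k+r+1}\beta_{r-1}),\ G(k,r+1)\bigr\}.
\]
Also $G(k,r)=0$ when $2k+r$ is large. Now expand $G(0,0)$.
\end{proof}

\subsection{Higher rank}
Let $\g$ be arbitrary again, and let $\nu\in Q_+$ involve at least three simple roots.

\begin{Definition}
The nodes of the graph $\Gamma_\nu$ are the pairs $(x,y)$ of total weight $\nu$, with $x,y\ne\one$, that lie in $\cT_\theta\times\cF_\theta$ for some generic $\theta$. We join
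\[
(x,\ y\dm_\eta z)\quad\text{to}\quad(x\dm_\theta y,\ z)
\]
whenever $\theta\le\eta$ are generic and $x\in\cT_\theta$, $y\in\cF_\theta\cap\cT_\eta$, $z\in\cF_\eta$ are different from $\one$ and have total weight $\nu$.
\end{Definition}

The graph depends only on the decorated polytopes of weight less than $\nu$. Let $\Lambda_b$ be the set of labels at the vertices of $P_b$ other than $0$ and $\wt b$. It determines $P_b$, since a label $(x,y)$ sits at $\wt x$.

\begin{Theorem}\label{th:graph}
The map $b\mapsto\Lambda_b$ is a bijection from the elements of weight $\nu$ to the connected components of $\Gamma_\nu$. If $n=\ph_i(b)>0$, then $\Lambda_b$ is the component containing $(\f_i^nb,\e_i^n\one)$.
\end{Theorem}

\begin{proof}
Consider an edge $[\mu,\mu']$ of $P_b$. Choose a form $\theta_0$ whose maximum on $P_b$ is attained exactly along this edge. Choose a form $\rho$, positive on the simple roots, with $\rho(\mu)\ne\rho(\mu')$; say $\rho(\mu)<\rho(\mu')$. For small $\epsilon>0$, generic forms $\theta$ and $\eta$ close enough to $\theta_0-\epsilon\rho$ and $\theta_0+\epsilon\rho$ satisfy $\theta\le\eta$ and select $\mu$ and $\mu'$. By (H), the labels at $\mu$ and $\mu'$ are $(x,y\dm_\eta z)$ and $(x\dm_\theta y,z)$, where $y=(b_\eta)^\theta\ne\one$. This has two consequences.

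First, every neighbor of a vertex labeled $(x,y)$ lies in $P_x$ or in $\wt x+P_y$. So that vertex is the $\theta$-vertex for every generic $\theta$ with $(x,y)\in\cT_\theta\times\cF_\theta$. Thus $x\dm_\theta y$ does not depend on $\theta$, and by (F) each node of $\Gamma_\nu$ lies in exactly one $\Lambda_b$.

Second, each edge of $P_b$ avoiding $0$ and $\nu$ gives an edge of $\Gamma_\nu$. By (C1), $P_b$ contains the weights along any crystal path from $\one$ to $b$, so $\dim P_b\ge3$. By Balinski's theorem \cite{Bal}, the edge graph of a $d$-dimensional polytope stays connected when fewer than $d$ vertices are deleted. Hence $\Lambda_b$ is nonempty and connected.

Conversely, take $x,y,z$ as in the definition of $\Gamma_\nu$. By (H), $x\dm_\theta y\in\cT_\eta$, and the element $b=(x\dm_\theta y)\dm_\eta z$ has $b_\theta=x$ and $b^\theta=y\dm_\eta z$. So both ends of the edge lie in $\Lambda_b$. This proves the first statement.

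For the second, choose a generic $\theta$ with $s_i\theta$ positive on all simple roots. Then $\cT_{s_i\theta}=B$, so $\f_i^nb\in\cT_\theta$ by (S). Since $\theta(\alpha_i)<0$, (C2) gives $b_\theta=\f_i^nb$, and hence $b^\theta=\e_i^n\one$.
\end{proof}

\begin{proof}[Proof of uniqueness in Theorem \ref{th:unique}]
By Theorem \ref{th:graph} and induction on height, it is enough to treat weights involving at most two simple roots. One simple root is covered by (W). The conditions restrict to the crystal of a subdiagram, so we may assume that $\g$ has rank 2. We must determine $(b_\theta,b^\theta)$ for each generic $\theta$.

Let $\theta\in\Theta$, with $\theta(\alpha_i)>0>\theta(\alpha_j)$, and use induction on height. If $\ph_j(b)>0$ or $\ph_i^*(b)>0$, then (C2) or (C4) recovers the label from that of a smaller element. Otherwise $b=\one$ or $\ph_i(b)>0$. In the latter case \eqref{eq:rec} tells us which of (A) and (B) is an equality, and Lemma \ref{lem:basic} recovers the label from a label of $\f_i^{\max}b$.

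Let $\theta\notin\Theta$. Then $\theta$ has constant sign on the convex cone of nonzero $\gamma\in\mathbb R_{\ge0}Q_+$ with $(\gamma,\gamma)\le0$. The rays through positive real roots accumulate only in that cone, so $\theta$ has one sign on all but finitely many of these roots. By Remark \ref{rem:star} we may assume that $\theta$ is negative on only $N<\infty$ of them. We use induction on $N$, for all $b$ at once. If $N=0$ the label is $(b,\one)$. Otherwise $\theta(\alpha_i)<0$ for some $i$. Then (C2) and (S) recover the label from that of $\sigma_i^{-1}\f_i^{\max}b$ at $s_i\theta$, and $s_i\theta$ is negative on $N-1$ positive real roots.
\end{proof}

This proof is an algorithm that computes $MV_b$ from the crystal alone.

\section{MV polytopes from PBW bases}\label{sec:pbw}

\subsection{Polite bases}\label{ss:polite}
Let $\cO$ be the graded dual of $U(\n)$, graded by $Q_+$. It is a commutative bialgebra. For $u\in\cO_\nu$, let $\Delta_\mu u$ be the component of the coproduct in $\cO_\mu\otimes\cO_{\nu-\mu}$, and let $\Pol(u)$ be the convex hull of $\{\mu:\Delta_\mu u\ne0\}$. The coproduct is multiplicative, so $\Pol(uv)\subset\Pol(u)+\Pol(v)$. For the same reason, if the $\theta$-vertices of $\Pol(u)$ and $\Pol(v)$ are $\wt u$ and $0$, then
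\begin{equation}\label{eq:lead}
\Delta_{\wt u}(uv)=u\otimes v .
\end{equation}
Define derivations of $\cO$ by $(\partial_iu)(X)=u(XE_i)$ and $(\partial_i^*u)(X)=u(E_iX)$. The following is a variant of Baumann's definition \cite{Bau}.

\begin{Definition}\label{def:polite}
A weight basis $\{u_b\}_{b\in B}$ of $\cO$ with $u_\one=1$ is {\bf perfect} if
$\partial_i^{n}u_b=n!\,u_{\f_i^nb}$ and $\partial_i^{n+1}u_b=0$ for $n=\ph_i(b)$, and likewise with stars. It is {\bf polite} if in addition:
\begin{enumerate}
\item At each vertex $\mu$ of $P_b=\Pol(u_b)$ we have $\Delta_\mu u_b=\pm u_x\otimes u_y$ for some $x,y\in B$. We take $(x,y)$ as the label of $\mu$.
\item For each generic $\theta$, the map $b\mapsto(b_\theta,b^\theta)$ is injective.
\end{enumerate}
\end{Definition}

For a perfect basis, $\ker\partial_i^{n+1}$ is spanned by the $u_b$ with $\ph_i(b)\le n$. It follows that $u_{\f_ib}$ occurs in $\partial_iu_b$ when $\ph_i(b)>0$. We write $\n_{\theta>0}$ for the sum of the root spaces of $\n$ on which $\theta$ is positive, and use similar notation for other conditions.

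\begin{Lemma}\label{lem:polite}
Let $\{u_b\}$ be polite.
\begin{enumerate}
\item If $u_b$ occurs in a homogeneous element $u$, then $P_b\subset\Pol(u)$. If $\mu$ is the $\theta$-vertex of $\Pol(u)$ and $u=\sum k_bu_b$, then $\Delta_\mu u=\sum\pm k_b\,u_{b_\theta}\otimes u_{b^\theta}$, summed over the $b$ with $\wt b_\theta=\mu$.
\item Condition {\rm(F)} holds. If $b=x\dm_\theta y$, then $u_xu_y$ is $\pm u_b$ plus a combination of $u_d$ with $h_d(\theta)<h_b(\theta)$. Moreover
\[
P_x\cup(\wt x+P_y)\subset P_b\subset P_x+P_y.
\]
\item For any $\theta$, generic or not, the $u_b$ with $b\in\cF_\theta$ span the annihilator of $\n_{\theta>0}U(\n)$, and those with $b\in\cT_\theta$ span the annihilator of $U(\n)\n_{\theta<0}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Among the $\theta$-vertices of the $P_b$ with $k_b\ne0$, let $\mu$ have the largest value of $\theta$. The formula for $\Delta_\mu u$ holds for this $\mu$, and its terms are linearly independent. So $\mu$ is the $\theta$-vertex of $\Pol(u)$. The inclusion follows because generic forms are dense.

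(ii) Coassociativity gives the first inclusion for any label $(x,y)$ of $P_b$. So $(b_\theta,b^\theta)\in\cT_\theta\times\cF_\theta$. For any $(x,y)\in\cT_\theta\times\cF_\theta$, the remaining claims follow by applying (i) and \eqref{eq:lead} to $u_xu_y$.

(iii) By the PBW theorem, $\n_{\theta>0}U(\n)=\sum_{\theta(\mu)>0}U(\n)_\mu U(\n)$. So $u$ annihilates this space exactly when $\theta\le0$ on $\Pol(u)$. Now use (i). The other case is symmetric.
\end{proof}

\begin{Proposition}\label{prop:polite}
For any polite basis, $b\mapsto P_b$ satisfies the conditions of Theorem \ref{th:unique}.
\end{Proposition}

\begin{proof}
Condition (W) is clear, and (F) is in Lemma \ref{lem:polite}.

For (H), write $b=b_\eta\dm_\eta z$ and $b_\eta=x\dm_\theta y$. Then $z\in\cF_\theta$ and $P_x\subset P_b\subset P_x+P_y+P_z$, so $\wt x$ is the $\theta$-vertex of $P_b$. Coassociativity gives
$u_{b_\theta}\otimes\Delta_{\wt y}u_{b^\theta}=\pm u_x\otimes u_y\otimes u_z$.
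Hence $b_\theta=x$. Since $\wt x+P_{b^\theta}\subset P_b$, the point $\wt y$ is the $\eta$-vertex of $P_{b^\theta}$, and its label is $(y,z)$.

We have $\Delta_\mu\partial_i=(1\otimes\partial_i)\Delta_\mu$. So $\Pol(\partial_iu)\subset\Pol(u)$, and (C1) follows from Lemma \ref{lem:polite}(i). Let $b=x\dm_\theta y$, $n=\ph_i(b)$ and $d=\f_i^nb$. The same identity gives $\partial_i^{n+1}u_y=0$ and
\[
n!\,\Delta_{\wt x}u_d=\pm u_x\otimes\partial_i^nu_y .
\]
Thus $\ph_i(y)\le n$. Equality holds exactly when $h_d(\theta)=h_b(\theta)$, and then $d=x\dm_\theta\f_i^ny$. If $\theta(\alpha_i)<0$, then $\partial_iu_x=0$, since otherwise $\wt x-\alpha_i\in P_x$. In that case $\partial_i^{\ph_i(y)+1}$ kills $u_xu_y$, in which $u_b$ occurs, so $n\le\ph_i(y)$. This proves (C2). Conditions (C3) and (C4) are symmetric.

It remains to prove (S). Let $\m\subset\n$ be the sum of the root spaces other than $\g_{\alpha_i}$. Then
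\[
U(\n)=U(\m)\oplus E_iU(\n)=U(\m)\oplus U(\n)E_i .
\]
So restriction identifies each of the algebras $K^*=\ker\partial_i^*$ and $K=\ker\partial_i$ with the graded dual $V$ of $U(\m)$. The $i$th copy of $\mathfrak{sl}_2$ acts integrably on $\m$ by derivations, and hence on $V$. The usual lift of $s_i$ gives an algebra isomorphism $\tau\colon K^*\to K$ that acts on weights by $s_i$. We claim that, when $\ph_i^*(b)=0$,
\begin{equation}\label{eq:tau}
\tau u_b\in\mathbb C^\times u_{\sigma_ib}+\operatorname{span}\{u_d:w_i(d)<w_i(b)\}.
\end{equation}
The transpose $D$ of $X\mapsto XE_i-E_iX$ is a lowering operator for this $\mathfrak{sl}_2$, with $V_\nu$ in weight $\langle\alpha_i^\vee,\nu\rangle$. It acts as $\partial_i$ on $K^*$ and as $-\partial_i^*$ on $K$. Let $V_{\le w}$ be the sum of the irreducible submodules of highest weight at most $w$. A vector of weight $2n-w$, with $n\geq 0$, lies in $V_{\le w}$ exactly when $D^{n+1}$ kills it. So, in both $K^*$ and $K$, the space $V_{\le w}$ is spanned by the basis vectors of width at most $w$. Now let $b=c(n,0)$ have width $w$. Then $u_c\in K\cap K^*$ generates an irreducible submodule of highest weight $w$. Both $D^nu_b$ and $D^{w-n}u_{\sigma_ib}$ are nonzero multiples of $u_c$. So, modulo $V_{\le w-1}$, the vectors $u_b$ and $u_{\sigma_ib}$ span opposite weight spaces of that submodule. This proves \eqref{eq:tau}.

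Let $\theta(\alpha_i)>0$. By Lemma \ref{lem:polite}(iii) and the PBW theorem, an element of $K^*$ lies in the span of $\{u_b\}_{b\in\cT_\theta}$ exactly when it kills $U(\m)\m_{\theta<0}$. It lies in the span of $\{u_b\}_{b\in\cF_\theta}$ exactly when it kills $\m_{\theta>0}U(\m)$. The same holds for $K$ and $s_i\theta$. So $\tau$ matches these subspaces for $\theta$ with those for $s_i\theta$. By \eqref{eq:tau}, $\sigma_i$ takes $\cT_\theta$ into $\cT_{s_i\theta}$ and $\cF_\theta$ into $\cF_{s_i\theta}$, wherever it is defined. Using \eqref{eq:phi}, we can therefore define a weight-preserving permutation $\pi$ of $\{\ph_i^*=0\}$ by
\[
\sigma_i\pi(x\dm_\theta y)=\sigma_ix\dm_{s_i\theta}\sigma_iy .
\]

Let $b=x\dm_\theta y$ with $\ph_i^*(b)=0$. Inverting Lemma \ref{lem:polite}(ii) inside $K^*$, we write $u_b$ as $\pm u_xu_y$ plus a combination of products $u_{x_1}u_{y_1}$, where $(x_1,y_1)\in\cT_\theta\times\cF_\theta$, both factors lie in $K^*$, and $\theta(x_1)<\theta(x)$. Apply $\tau$ and use \eqref{eq:lead}. The $s_i\theta$-vertex of $\Pol(\tau u_b)$ is $s_i\wt x$, and the component of the coproduct there is $\pm\tau u_x\otimes\tau u_y$. By \eqref{eq:tau} and Lemma \ref{lem:polite}(i), $u_{\sigma_i\pi(b)}$ occurs in $\tau u_b$. By \eqref{eq:tau} again, $\pi(b)=b$ or $w_i(\pi(b))<w_i(b)$. Since $\pi$ permutes finitely many elements in each weight, it is the identity. This is (S).
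\end{proof}

\subsection{Relationship with the canonical basis}
The basis of $\cO$ dual to the specialization of $\cB$ is perfect \cite[\S5]{Kas}, \cite[\S14.3]{Lus93}. The next proof uses no positivity, so it covers non-symmetric types.

\begin{Proposition}\label{prop:canonical}
The dual canonical basis is polite.
\end{Proposition}

\begin{proof}
Fix a generic $\theta$. For $t\in\mathbb R$ put
\[
J_\nu(t)=\sum_{0\le\mu\le\nu,\ \theta(\mu)>t}\U_\mu\U_{\nu-\mu}.
\]
An element $X\in\U_\nu$ is orthogonal to $J_\nu(t)$ exactly when $r(X)$ has no component in $\U_\mu\otimes\U_{\nu-\mu}$ with $\theta(\mu)>t$. Given $0\le\mu\le\nu$, write
\[
J=J_\nu(\theta(\mu)),\quad J^+=J+\U_\mu\U_{\nu-\mu},\quad J_1=J_\mu(\theta(\mu)),\quad J_2=J_{\nu-\mu}(0).
\]
Let $S$ be the set of pairs $(x,y)\in\cB\times\cB$ of weights $(\mu,\nu-\mu)$ with $x\notin J_1$ and $y\notin J_2$. We claim that $J$ and $J^+$ are spanned by subsets of $\cB$, and that there is a bijection $(x,y)\mapsto b$ from $S$ to $\cB\cap(J^+\setminus J)$ with $xy\equiv\pm b$ modulo $J$.

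We use induction on the height of $\nu$, and then descending induction on $\theta(\mu)$. The space $J$ is zero or is the previous $J^+$, so it is spanned by a subset of $\cB$. If $\mu$ is $0$ or $\nu$, nothing remains to prove. Otherwise $J_1$ and $J_2$ are also spanned by subsets of $\cB$. Since $J_1\U_{\nu-\mu}+\U_\mu J_2\subset J$, the products $xy$ with $(x,y)\in S$ span $J^+/J$.

Let $x^\circ$, $y^\circ$ and $b^\circ$ be the orthogonal projections of canonical basis elements $x\notin J_1$, $y\notin J_2$ and $b\notin J$ to $J_1^\perp$, $J_2^\perp$ and $J^\perp$. By almost orthonormality these exist, and they are congruent to $x$, $y$ and $b$ modulo $q^{-1}\cL$. The element $r(x^\circ y^\circ)=r(x^\circ)r(y^\circ)$ has no component whose first weight has $\theta$-value above $\theta(\mu)$, and its component of first weight $\mu$ is $x^\circ\otimes y^\circ$. Therefore $x^\circ y^\circ$ is the projection of $xy$ to $J^\perp$, and
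\[
(x^\circ y^\circ,x_1^\circ y_1^\circ)=(x^\circ,x_1^\circ)(y^\circ,y_1^\circ)
\]
for all $(x_1,y_1)\in S$. So these products are almost orthonormal.

We now use the argument of \cite[\S14.2]{Lus93}. We have $x^\circ y^\circ=\sum_{b\notin J}k_bb^\circ$, where $k_b\in\mathbb Z[q,q^{-1}]$ is the coefficient of $b$ in $xy$ and is bar invariant. Let $N$ be the largest degree of a $k_b$. At $q=\infty$, the function $q^{-2N}(x^\circ y^\circ,x^\circ y^\circ)$ equals the sum of the squares of the coefficients of $q^N$ in the $k_b$. Hence $N=0$ and that sum is $1$. By bar invariance the $k_b$ are constants, so
\begin{equation}\label{eq:circ}
x^\circ y^\circ=\pm b^\circ
\end{equation}
for a single $b$. Distinct pairs give distinct $b$, by almost orthonormality. This proves the claim.

Every $b\in\cB$ of weight $\nu$ lies in $J^+\setminus J$ for exactly one $\mu$. At $q=1$ the claim says that $\mu$ is the $\theta$-vertex of $\Pol(u_b)$, that $\Delta_\mu u_b=\pm u_x\otimes u_y$, and that $(x,y)$ determines $b$.
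\end{proof}

Propositions \ref{prop:polite} and \ref{prop:canonical} complete the proof of Theorem \ref{th:unique}.

\subsection{Relationship with MV polytopes}
Let $\{b^\vee\}$ be the basis of $\U^+$ dual to $\cB$. Fix generic forms $\theta_1\le\dots\le\theta_k$. A {\bf PBW monomial} for this chain is a product $y_0^\vee y_1^\vee\cdots y_k^\vee$ with
\[
y_0\in\cT_{\theta_1},\qquad y_l\in\cF_{\theta_l}\cap\cT_{\theta_{l+1}}\ \ (0<l<k),\qquad y_k\in\cF_{\theta_k}.
\]
The chain plays the part of a convex order, and the factors play the part of powers of root vectors. The {\bf path} of the monomial passes through $0$ and the partial sums of the $\wt y_l$.

\begin{Theorem}\label{th:pbw}
For each chain, the PBW monomials form an $\cA$-basis of $\cL$. The monomial $y_0^\vee\cdots y_k^\vee$ is congruent modulo $q^{-1}\cL$ to $\pm b$, where
\[
b=(\cdots(y_0\dm_{\theta_1}y_1)\cdots)\dm_{\theta_k}y_k .
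\]
As the chain varies, the convex hull of the paths of the monomials congruent to $\pm b$ is $MV_b$.
\end{Theorem}

\begin{proof}
By (F) and (H), the displayed formula is a bijection from the tuples $(y_l)$ to $B$, and $\wt y_0+\dots+\wt y_{l-1}$ is the $\theta_l$-vertex of $MV_b$. So it is enough to prove the congruence.

Put $\theta=\theta_k$, $X=y_0^\vee\cdots y_{k-1}^\vee$ and $\mu=\wt X$, and keep the notation of the last proof. Each of $y_0,\dots,y_{k-1}$ lies in $\cT_\theta$ and $r$ is multiplicative, so $X\in J_1^\perp$. By induction on $k$, $X$ lies in $\cL$ and is congruent to $\pm b_\theta$. Likewise $y_k^\vee\in\cL\cap J_2^\perp$ is congruent to $y_k=b^\theta$. The $x^\circ$ and the $y^\circ$ are $\cA$-bases of $\cL\cap J_1^\perp$ and $\cL\cap J_2^\perp$. Expanding in these bases and using \eqref{eq:circ} gives $Xy_k^\vee\equiv\pm b$.
\end{proof}

The sign is always $+$, by Corollary \ref{cor:sign} below.

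\section{Comparing combinatorial, KLR and geometric MV polytopes}\label{sec:compare}

\subsection{MV polytopes from KLR algebras}
Consider the KLR algebras $R(\nu)$ of type $\g$ over any field, and their finite dimensional graded modules up to shift. Their complexified Grothendieck group is $\cO$, with product given by induction $\circ$ and coproduct by restriction. The simple modules are absolutely simple, and their classes $[L_b]$ form a perfect basis \cite{KL,LV}. The polytope of $L_b$ defined in \cite{TW} is $\Pol([L_b])$.

\begin{Theorem}\label{th:klr}
The polytope of $L_b$ is $MV_b$. If its vertex $\mu$ is labeled $(x,y)$, then $\Res_{\mu,\wt b-\mu}L_b\cong L_x\boxtimes L_y$. In particular, these data do not depend on the field.
\end{Theorem}

\begin{proof}
By Theorem \ref{th:unique} and Proposition \ref{prop:polite}, it suffices to check politeness. The argument is that of \cite[\S2]{TW}. Let $\mu$ be the $\theta$-vertex of $\Pol([L_b])$, and let $L_x\boxtimes L_y$ be a simple submodule of the restriction. Restriction is exact and transitive, so the $\theta$-vertices for $L_x$ and $L_y$ are $\mu$ and $0$. By \eqref{eq:lead}, the restriction of $L_x\circ L_y$ is the simple module $L_x\boxtimes L_y$. By adjunction $L_b$ is a quotient of $L_x\circ L_y$, so it has the same restriction. It is the only composition factor whose restriction is nonzero, so $(x,y)$ determines $b$.
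\end{proof}

\begin{Corollary}\label{cor:sign}
All signs in Definition \ref{def:polite} and Theorem \ref{th:pbw} are $+$.
\end{Corollary}

\begin{proof}
Order $B$ lexicographically by string data, for a fixed sequence containing each index infinitely often. In any perfect basis, the value of $u_d$ on the divided power monomial given by the string data of $b$ is $1$ if $d=b$, and $0$ if $d<b$. So the matrix relating two perfect bases is unitriangular. Expand an element $u_b$ of a polite basis in the KLR basis, and apply Lemma \ref{lem:polite}(i). The coefficient of $[L_{b_\theta}]\otimes[L_{b^\theta}]$ in $\pm u_{b_\theta}\otimes u_{b^\theta}$ is then $1$, so the sign is $+$. The signs in Theorem \ref{th:pbw} are products of these.
\end{proof}

\subsection{MV polytopes from quiver varieties}
Suppose the Cartan matrix is symmetric. The irreducible components $Z_b$ of the varieties of nilpotent modules over the preprojective algebra are indexed by $B$, with $\ph_i(b)$ the generic dimension of the $i$-cosocle \cite{KS}. Let $\mathrm{HN}_b$ be the convex hull of the dimension vectors of the submodules of a general $M\in Z_b$.

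We use the following results from \cite[\S1.4, Theorem 4.4 and the surrounding discussion]{BKT}. For generic $\theta$, the $\theta$-vertex of $\mathrm{HN}_b$ is the dimension vector of a unique submodule $M_\theta$. The pair $(M_\theta,M/M_\theta)$ is a general point of some $Z_x\times Z_y$, and $(x,y)$ determines $b$. We label the vertex by $(x,y)$.

\begin{Theorem}\label{th:hn}
In every symmetric type, $\mathrm{HN}_b=MV_b$ as decorated polytopes.
\end{Theorem}

\begin{proof}
We follow Baumann's finite type argument \cite[Proposition 3.11]{Bau}. Define $\delta_M\in\cO$ by letting $\delta_M(E_{i_1}\cdots E_{i_n})$ be the Euler characteristic of the variety of composition series of $M$ whose factors, from the bottom, are the simple modules at $i_1,\dots,i_n$. The elements $u_b=\delta_M$, for $M$ general in $Z_b$, form the dual semicanonical basis, which is perfect \cite{Lus00,GLS}. Clearly $\Pol(u_b)\subset\mathrm{HN}_b$. At the $\theta$-vertex $\mu$ of $\mathrm{HN}_b$, uniqueness of $M_\theta$ gives
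\[
\Delta_\mu u_b=\delta_{M_\theta}\otimes\delta_{M/M_\theta}=u_x\otimes u_y\ne0 .
\]
So $\Pol(u_b)=\mathrm{HN}_b$, the labels agree, and the basis is polite. Now apply Proposition \ref{prop:polite} and Theorem \ref{th:unique}.
\end{proof}

\subsection{Semistable elements and root multiplicities in rank 2}
Let $\g$ be hyperbolic of rank 2, and put $p_r=-\langle\alpha_r^\vee,\alpha_{r+1}\rangle$ with subscripts modulo 2. Fix $\nu=n_0\alpha_0+n_1\alpha_1\in Q_+$ with $(\nu,\nu)<0$, and define $\theta$ by $\theta(\alpha_0)=n_1$ and $\theta(\alpha_1)=-n_0$. The integers $t_r=\theta(\beta_r)$ are positive, and are given by
\[
t_{-1}=n_0,\qquad t_0=n_1,\qquad t_{r+1}=p_rt_r-t_{r-1}.
\]
Call an element $b$ of weight $\nu$ {\bf semistable} if $\theta\le0$ on $MV_b$. By Theorem \ref{th:klr}, this says that $L_b$ is semi-cuspidal in the sense of \cite{TW} for the corresponding convex order. In symmetric type it also says that a general module in $Z_b$ is $\theta$-semistable.

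\begin{Theorem}\label{th:mult}
The string data of the semistable elements of weight $\nu$ are exactly the sequences $(a_0,a_1,\dots)$ of nonnegative integers with $\sum a_{2k}=n_0$ and $\sum a_{2k+1}=n_1$ such that
\begin{equation}\label{eq:ineq}
\sum_{k=0}^{m-1}\bigl(t_{r_k}\,a_{2k+r_k}-t_{r_k-1}\,a_{2k+r_k+1}\bigr)\ge0
\end{equation}
for all $m\ge1$ and all $0\le r_0\le\dots\le r_{m-1}$. The number of these sequences is the coefficient of $e^\nu$ in
$\prod_{\beta\in Q\cap\mathbb Q_{>0}\nu}(1-e^\beta)^{-\dim\g_\beta}$.
If $\gcd(n_0,n_1)=1$, it is $\dim\g_\nu$.
\end{Theorem}

\begin{proof}
Since $\theta(\nu)=0$, an element is semistable exactly when $g_b(\theta)=0$. By Corollary \ref{cor:formula} this is \eqref{eq:ineq}.

We must check that every solution of \eqref{eq:ineq} is the string data of some element. Let $z_r$ be the coefficient of $\alpha_0$ in $\beta_r$. A finitely supported sequence of nonnegative integers is string data if and only if $z_ra_r\ge z_{r-1}a_{r+1}$ for all $r\ge1$; see \cite[\S2]{Lit} or \cite[\S4]{NZ}. The sequences $z_r$ and $t_r$ satisfy the same recursion, so $z_rt_{r-1}-z_{r-1}t_r$ is constant, equal to $n_0>0$. Hence the required inequality follows from $t_ra_r\ge t_{r-1}a_{r+1}$, which is the case $m=1$ of \eqref{eq:ineq}.

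By Lemma \ref{lem:polite}(iii) and the PBW theorem, the number of semistable elements is $\dim U(\n_{\theta\le0})_\nu=\dim U(\n_{\theta=0})_\nu$. This is the stated coefficient.
\end{proof}

\begin{Remark}
Up to conventions, the Dyck path condition in \cite{Tin} is the case $(r_k)=(0,\dots,0)$ of \eqref{eq:ineq}, and the refined condition there is the case $(0,\dots,0,1,\dots,1)$. For $p_0=p_1=3$ and $(n_0,n_1)=(15,16)$, Tingley's best bound exceeds the multiplicity by one, and he identifies the extra sequence as $(10,3,5,13)$. Here $t_1=33$ and $t_2=83$, and that sequence violates \eqref{eq:ineq} for $m=1$ and $r_0=2$, since $83\cdot5<33\cdot13$.
\end{Remark}

\begin{thebibliography}{BDKT}

\bibitem[And]{And} J. Anderson, A polytope calculus for semisimple groups, \emph{Duke Math. J.} 116 (2003).

\bibitem[Bal]{Bal} M. Balinski, On the graph structure of convex polyhedra in $n$-space, \emph{Pacific J. Math.} 11 (1961).

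\bibitem[Bau]{Bau} P. Baumann, On Mirkovi\'c--Vilonen polytopes, arXiv:2401.10340.

\bibitem[BDKT]{BDKT} P. Baumann, T. Dunlap, J. Kamnitzer and P. Tingley, Rank 2 affine MV polytopes, arXiv:1202.6416.

\bibitem[BKT]{BKT} P. Baumann, J. Kamnitzer and P. Tingley, Affine Mirkovi\'c--Vilonen polytopes, \emph{Publ. Math. IH\'ES} 120 (2014); arXiv:1110.3661.

\bibitem[BN]{BN} J. Beck and H. Nakajima, Crystal bases and two-sided cells of quantum affine algebras, \emph{Duke Math. J.} 123 (2004).

\bibitem[Boz]{Boz} T. Bozec, Irreducible components of the global nilpotent cone, \emph{Int. Math. Res. Not.} (2022).

\bibitem[CT]{CT} P. Chan and P. Tingley, Quiver varieties and root multiplicities in rank 3, arXiv:2508.04804.

\bibitem[GLS]{GLS} C. Geiss, B. Leclerc and J. Schr\"oer, Semicanonical bases and preprojective algebras, \emph{Ann. Sci. \'Ecole Norm. Sup.} 38 (2005).

\bibitem[Kam07]{Kam07} J. Kamnitzer, The crystal structure on the set of Mirkovi\'c--Vilonen polytopes, \emph{Adv. Math.} 215 (2007).

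\bibitem[Kam10]{Kam10} J. Kamnitzer, Mirkovi\'c--Vilonen cycles and polytopes, \emph{Ann. of Math.} 171 (2010).

\bibitem[KLL]{KLL} S.-J. Kang, K.-H. Lee and K. Lee, A combinatorial approach to root multiplicities of rank 2 hyperbolic Kac--Moody algebras, arXiv:1501.02026.

\bibitem[Kas]{Kas} M. Kashiwara, Global crystal bases of quantum groups, \emph{Duke Math. J.} 69 (1993).

\bibitem[KS]{KS} M. Kashiwara and Y. Saito, Geometric construction of crystal bases, \emph{Duke Math. J.} 89 (1997).

\bibitem[KL]{KL} M. Khovanov and A. Lauda, A diagrammatic approach to categorification of quantum groups I, \emph{Represent. Theory} 13 (2009); II, \emph{Trans. Amer. Math. Soc.} 363 (2011).

\bibitem[LV]{LV} A. Lauda and M. Vazirani, Crystals from categorified quantum groups, \emph{Adv. Math.} 228 (2011).

\bibitem[Lit]{Lit} P. Littelmann, Cones, crystals, and patterns, \emph{Transform. Groups} 3 (1998).

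\bibitem[Lus93]{Lus93} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem[Lus00]{Lus00} G. Lusztig, Semicanonical bases arising from enveloping algebras, \emph{Adv. Math.} 151 (2000).

\bibitem[MT14]{MT14} D. Muthiah and P. Tingley, Affine PBW bases and MV polytopes in rank 2, \emph{Selecta Math.} 20 (2014); arXiv:1209.2205.

\bibitem[MT18]{MT18} D. Muthiah and P. Tingley, Affine PBW bases and affine MV polytopes, \emph{Selecta Math.} 24 (2018).

\bibitem[NZ]{NZ} T. Nakashima and A. Zelevinsky, Polyhedral realizations of crystal bases for quantized Kac--Moody algebras, \emph{Adv. Math.} 131 (1997).

\bibitem[Sai]{Sai} Y. Saito, PBW basis of quantized universal enveloping algebras, \emph{Publ. Res. Inst. Math. Sci.} 30 (1994).

\bibitem[Tin]{Tin} P. Tingley, A quiver variety approach to root multiplicities, arXiv:1910.04637.

\bibitem[TW]{TW} P. Tingley and B. Webster, Mirkovi\'c--Vilonen polytopes and Khovanov--Lauda--Rouquier algebras, \emph{Compos. Math.} 152 (2016); arXiv:1210.6921.

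\end{thebibliography}

\end{document}
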